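# State evolution for every Lipschitz algorithm: Reduction to approximate message passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** State evolution describes first-order methods on Gaussian data, and it was recently extended to saddle point updates. We show that it needs no assumption on how an algorithm is organized. We consider any map from a Gaussian matrix to a fixed number of vectors that is Lipschitz with a dimension-free constant $L$, and prove two results. First, to any accuracy $\varepsilon$, the output and its product with the matrix are described by a state evolution whose length is polynomial in $L/\varepsilon$. Second, the map is itself an approximate message passing (AMP) algorithm with Lipschitz denoisers, up to a change of $\varepsilon$ in the output and a change of $\varepsilon$, in operator norm, in the matrix. Neither result assumes separability or permutation symmetry. It follows that Lipschitz algorithms and AMP reach the same optimal value for every objective that is Lipschitz in these two norms. The proofs use Hermite degree in place of the iteration count, and build the denoisers from flows that preserve Gaussian measure exactly.

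## 1 Introduction

The average-case analysis of algorithms in high dimensions relies heavily on *state evolution*, a description in which a large random matrix is replaced by a few Gaussian vectors. It was first established for AMP [2, 3], and later for non-separable denoisers [4] and general first-order methods [5], with dimension-free couplings in [6]. Celentano, Cheng, Pananjady and Verchand [1] extended it to iterations that solve a strongly convex–concave saddle point problem at each step. These proofs follow the algorithm one step at a time, and each new kind of step has needed a new argument. We ask whether the steps matter at all.

Let $A$ be drawn from the Gaussian orthogonal ensemble (GOE). An AMP algorithm has the form
$$
w_t=f_t(z_1,\dots,z_{t-1}),\qquad z_t=Aw_t-\sum_{s<t}b_{ts}w_s, \tag{AMP}
$$
with Lipschitz denoisers $f_t$ and scalar Onsager coefficients $b_{ts}$. A much larger class of algorithms is defined by the single inequality
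$$
\|F(A)-F(A')\|\le L\,\|A-A'\|, \tag{Lipschitz}
$$
where both norms are Frobenius norms and $L$ does not depend on the dimension. Such a map need not be iterative, and it may act on the individual entries of $A$. This is the class against which Huang and Sellke [7] proved tight lower bounds in spin glasses. Among the open problems in [1] are to relate this class to saddle updates, and to extend state evolution beyond those updates.

Several results suggest that the two classes are equally powerful. For even spin glasses, the Lipschitz threshold of [7] equals the value reached by the AMP algorithm of [8]. Huang, Sellke and Sun [9] recently found the empirical distributions that Lipschitz algorithms can attain in projection pursuit, and constructed a matching AMP algorithm. Montanari and Subag [10] found the Lipschitz threshold for random polynomial equations. Each of these works treats a particular symmetric problem, and proves the lower bound and analyzes the matching algorithm separately. In a related direction, low-degree polynomials and AMP have the same error in rank-one estimation [11, 12], and permutation-equivariant polynomial iterations have a tree expansion [13]. To our knowledge, no earlier result gives a state evolution for an arbitrary Lipschitz algorithm or converts one into AMP.

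### Contributions and organization

We obtain both for Gaussian matrices. Section 2 sets up the two classes, and Section 3 states the results. Theorem 3.1 gives a state evolution, of the same type as in [1], for every Lipschitz algorithm. Theorem 3.2 shows that every Lipschitz algorithm can be coupled with an AMP algorithm run on a matrix that is close in operator norm. The theorems are proved in Sections 4 and 5. Section 6 discusses their limits, and two standard lemmas are proved in the appendix.

The proofs start from the Gaussian integration by parts formula, which splits multiplication by $A$ into an operator that raises Hermite degree and one that lowers it. Bellec and Zhang [14] use this splitting to debias convex estimators. We show that for any Lipschitz algorithm the raising part behaves like a fresh Gaussian vector and the lowering part is the Onsager term. Ordering vectors by degree then supplies the causal structure that the algorithm lacks.

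Several ingredients adapt known ideas. Lemma 4.3 is in the spirit of the contraction criteria for Wiener chaos [15]. Flows of divergence-free fields on Gaussian space go back to Cruzeiro [16]. Lemma 5.2 uses Kato's adiabatic transport of eigenspaces [17], and Lemma A.2 is a version of the semigroup argument of Otto and Villani [18].

### Notation

We write $\|\cdot\|$ for the Euclidean, Frobenius or Hilbert–Schmidt norm, and $\|\cdot\|_{\rm op}$ for the operator norm. For a random element, $\|f\|_q=(\mathbb E\|f\|^q)^{1/q}$. For an orthogonal projection $P$, let $P^\perp=I-P$. The symmetric $n\times n$ matrices are denoted by $\mathbb S_n$. We write $A\sim{\rm GOE}(n)$ if $\sqrt{n/2}\,A$ is a standard Gaussian vector in $(\mathbb S_n,\|\cdot\|)$. Then off-diagonal entries have variance $1/n$, and $\|A\|_{\rm op}\to2$ in every $L^q$.

## 2 Formal setting

### 2.1 Two families of algorithms

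**Definition 2.1 (Lipschitz algorithm).** An $L$-Lipschitz algorithm with $r$ outputs is a map $F:\mathbb S_n\to\mathbb R^{n\times r}$ that satisfies (Lipschitz) and $\|F\|\le1$.

Signals, noise and initializations are held fixed and regarded as part of $F$. A map that is bounded and Lipschitz only on $\{\|A\|_{\rm op}\le3\}$ fits the definition after we rescale it and first project $A$ onto this convex set. The projection changes $A$ with exponentially small probability.

**Definition 2.2 (State evolution).** Let $g_1,\dots,g_T\sim\mathsf N(0,I_n/n)$ and $Z\sim{\rm GOE}(n)$ be independent. A state evolution of length $T$ and constant $C$ is given by maps $f_t:(\mathbb R^n)^{t-1}\times\mathbb S_n\to\mathbb R^n$, each $C$-Lipschitz and bounded in norm by $C$, such that
$$
w_t^{\rm SE}=f_t(g_1,\dots,g_{t-1};Z)\quad\text{satisfy}\quad \mathbb E\langle w_s^{\rm SE},w_t^{\rm SE}\rangle=\mathbb 1\{s=t\}.
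$$
We set
$$
b_{ts}=\mathbb E\langle g_s,w_t^{\rm SE}\rangle,\qquad \widehat w^{\rm SE}_t=\sum_{s<t}b_{ts}w_s^{\rm SE},\qquad y_t^{\rm SE}=g_t+\widehat w_t^{\rm SE}.
$$
The *depth* is at most $p$ if the indices split into $p$ consecutive batches such that each $f_t$ uses only the $g_s$ from earlier batches.

We collect these vectors into $n\times T$ matrices $G^{\rm SE},W^{\rm SE},\widehat W^{\rm SE},Y^{\rm SE}$. Dropping superscripts, they satisfy
$$
\mathbb E\,G^\top G=\mathbb E\,W^\top W,\qquad \mathbb E\,G^\top W=\mathbb E\,W^\top\widehat W .
$$
These are the expectation relations of [1], written for a symmetric matrix and with orthonormal iterates. The matrix $Z$ is auxiliary randomness.

**Definition 2.3 (AMP).** The AMP algorithm associated with a state evolution takes a matrix $A'\sim{\rm GOE}(n)$ independent of $Z$ and computes
$$
w'_t=f_t(z_1,\dots,z_{t-1};Z),\qquad z_t=A'w'_t-\sum_{s<t}b_{ts}w'_s .
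$$
Its output is $W'\Theta$, where $W'=[w'_1|\cdots|w'_T]$ and $\Theta\in\mathbb R^{T\times r}$ is deterministic with $\|\Theta\|\le1$.

It is known that $(W',A'W')$ follows $(W^{\rm SE},Y^{\rm SE})$; see Lemma A.1. The depth counts the rounds of matrix multiplication.

### 2.2 Illustrative examples

**Example 1: Rectangular data and saddle updates.** An $n_1\times n_2$ Gaussian matrix $X$, with $n_1\asymp n_2$, is a constant multiple of the off-diagonal block of $A\sim{\rm GOE}(n_1+n_2)$. Given outputs $u(X)$ and $v(X)$, let $F$ have columns $(u,0)$ and $(0,v)$. Then $AF$ contains $X^\top u$ and $Xv$, up to scaling. An AMP algorithm for $A$ is a first-order method for $X$, with the diagonal blocks as auxiliary randomness. Its updates may read the iterates on both sides.

A saddle update of [1] finds the zero of a $\mu$-strongly monotone operator. Changing $X$ by $H$ moves this zero by at most $\|H\|_{\rm op}\|(u,v)\|/\mu$. Hence any fixed number of first-order and saddle updates, with Lipschitz dependence on the past, is a Lipschitz algorithm. ♣

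**Example 2: Monotone inclusions and spectral filters.** Let $\mathcal T$ be maximal monotone with $0\in\mathcal T(0)$, let $\lambda>3$, and let $\|b\|\le1$. The solution of $b\in(\lambda I+A)v+\mathcal T(v)$ is a Lipschitz algorithm. This allows hard constraints and operators that are not gradients. The map $A\mapsto\chi(A)b$ is also a Lipschitz algorithm when $\chi$ is bounded and Lipschitz, because
$$
\|\chi(M)-\chi(M')\|\le{\rm Lip}(\chi)\,\|M-M'\|\quad\text{for symmetric }M,M'. \tag{2.1}
$$
This follows by expanding both sides in the two eigenbases. ♣

**Example 3: Entrywise operations.** Replace each $A_{ij}$ by $\varphi_{ij}(\sqrt nA_{ij})/\sqrt n$, where $\varphi_{ij}=\varphi_{ji}$ is $1$-Lipschitz, and then run any Lipschitz algorithm. The result is again a Lipschitz algorithm. This covers clipping and arbitrary patterns of masking or reweighting. ♣

## 3 Main results

Throughout, fix $L\ge1$, $r\in\mathbb N$ and $\varepsilon\in(0,1)$, and let
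$$
D=\lceil 200\,rL^2/\varepsilon^2\rceil .
$$

### 3.1 State evolution

**Theorem 3.1.** *There are $C$ and $n_0$, depending only on $(L,r,\varepsilon)$, such that the following holds for all $n\ge n_0$. For every $L$-Lipschitz algorithm $F$ there exist a state evolution of depth at most $D+1$, length at most $r(D+1)^2$ and constant $C$, a deterministic matrix $\Theta$ with $\|\Theta\|\le1$, and a coupling with $A\sim{\rm GOE}(n)$ such that*
$$
\mathbb E\big\|F(A)-W^{\rm SE}\Theta\big\|+\mathbb E\big\|AF(A)-Y^{\rm SE}\Theta\big\|\le\varepsilon .
$$

If $\psi$ is $1$-Lipschitz, then $\psi(F(A),AF(A))$ has fluctuations of order $L/\sqrt n$. It is therefore predicted, to within $\varepsilon+O_{\mathbb P}(L/\sqrt n)$, by the deterministic quantity $\mathbb E\,\psi(W^{\rm SE}\Theta,Y^{\rm SE}\Theta)$. The test function need not be separable.

For an iterative algorithm, we may put any $r$ iterates into $F$. The length of the state evolution then depends on the number of iterations only through $L$.

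### 3.2 Reduction to AMP

Our second result controls the joint law of the output and the whole matrix.

**Theorem 3.2.** *There are $C$ and $n_0$, depending only on $(L,r,\varepsilon)$, such that the following holds for all $n\ge n_0$. For every $L$-Lipschitz algorithm $F$ there exist an AMP algorithm of depth at most $D+1$, with length and constant at most $C$, and a coupling of its input $(A',Z)$ with $A\sim{\rm GOE}(n)$ such that*
$$
\mathbb E\|A-A'\|_{\rm op}+\mathbb E\big\|F(A)-W'\Theta\big\|\le\varepsilon .
$$

One cannot take $A'=A$. Consider $F(A)={\rm diag}(A)/2$, projected onto the unit ball. After $T$ matrix–vector products, with $P$ the projection onto the queries, $A_{ii}$ has conditional variance $2\|P^\perp e_i\|^4/n$. These variances sum to at least $2(1-T/n)^2$, so $o(n)$ products reveal a vanishing fraction of the variance of $F(A)$. Since $F$ is Lipschitz, the same example rules out closeness of $A$ and $A'$ in Frobenius norm.

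Call $\Psi:\mathbb S_n\times\mathbb R^{n\times r}\to\mathbb R$ an *objective* if it is $1$-Lipschitz for the norm $\|A\|_{\rm op}+\|V\|$. After scaling, and on the range $\|A\|_{\rm op}\le3$, $\|v\|\le1$, objectives include $\langle v,Av\rangle$, any Lipschitz loss of $(v,Av)$, and the distance from $v$ to any constraint set. They also include functionals of the landscape near the output, such as $\sup_{x\in\Sigma}\{\langle x,Ax\rangle-\|x-v\|\}$ for any subset $\Sigma$ of the unit ball. By Theorem 3.2, one AMP algorithm matches $F$ on all objectives at once.

Given objectives $\Psi_n$, let $\mathsf{LIP}_n(L)$ be the supremum of $\mathbb E\,\Psi_n(A,F(A))$ over $L$-Lipschitz algorithms. Let $\mathsf{AMP}_n(C)$ be the corresponding supremum over AMP algorithms with length and constant at most $C$, with the output projected onto the unit ball.

**Corollary 3.3.** *For every sequence of objectives,*
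$$
\lim_{L\to\infty}\limsup_{n\to\infty}\mathsf{LIP}_n(L)=\lim_{C\to\infty}\limsup_{n\to\infty}\mathsf{AMP}_n(C),
$$
*and the same holds with $\liminf$.*

*Proof.* Theorem 3.2 gives "$\le$". For the converse, fix $Z$ and run AMP on the projection of $A$ onto $\{\|A\|_{\rm op}\le3\}$. Since $|b_{ts}|\le1$, the output is Lipschitz in $A$ with a constant depending only on $C$. The projection changes the expected objective by $o(1)$, and some value of $Z$ does at least as well as the average. ∎

In particular, with Lipschitz constants held fixed as $n\to\infty$, neither saddle updates nor any other higher-order update can improve on the best AMP algorithm.

## 4 Proof of Theorem 3.1: Lipschitz algorithms have a state evolution

Both theorems are proved by compactness. It suffices to show that every sequence of $L$-Lipschitz algorithms, in dimensions tending to infinity, has a subsequence along which the conclusion holds with one fixed $C$. Indeed, if a theorem failed, we could pick for each $j$ a counterexample in dimension at least $j$ to the conclusion with $C=j$.

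So all objects below are sequences indexed by $n$, and we pass to subsequences as needed. A *function* is a map from $\mathbb S_n$ to a Euclidean space whose dimension may depend on $n$.

### 4.1 Gaussian calculus

Let $B=\sqrt{n/2}\,A$, and let $\nabla$ denote the derivative with respect to $B$. Write $\partial_{ij}$ for the derivative in the direction $(e_ie_j^\top+e_je_i^\top)/2$, so that $\|\nabla f\|^2=\sum_{i,j}\|\partial_{ij}f\|^2$. Let $J_k$ be the projection onto the $k$-th Hermite chaos, and let $\mathcal N=B\cdot\nabla-\Delta=\sum_kkJ_k$. We use three standard facts [19], all with dimension-free constants.

- **(G1)** $\|\nabla f\|_2^2=\sum_kk\|J_kf\|_2^2$.
- **(G2)** If $f$ is a polynomial of degree at most $k$, then $\|f\|_q\le C_{k,q}\|f\|_2$.
- **(G3)** $e^{-\mathcal N}f(A)=\mathbb E f(e^{-1}A+\sqrt{1-e^{-2}}\,\widetilde A)$, where $\widetilde A\sim{\rm GOE}(n)$. Differentiating the Gaussian kernel and applying Bessel's inequality gives $\|\nabla e^{-\mathcal N}f\|\le\sup\|f\|$ pointwise.

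If $f$ is $L$-Lipschitz in $A$, then $\|\nabla f\|_{\rm op}\le L\sqrt{2/n}$. By (G1), such an $f$ has variance at most $2L^2/n$ if it is scalar. If it takes values in $\mathbb R^{n\times m}$, then $\|\nabla f\|^2\le2mL^2$, and so
$$
\|f-J_{\le\ell}f\|_2^2\le\frac{2mL^2}{\ell+1}. \tag{4.1}
$$

Let $\Gamma_f$ be the matrix with $n$ rows whose entry in row $i$ and column $(j,l)$ is $\partial_{ij}f_l$. Thus $\|\Gamma_f\|=\|\nabla f\|$. For an $\mathbb R^n$-valued function $w$, define
$$
(\mathsf aw)_i=\sqrt{2/n}\,\sum_j\partial_{ij}w_j,\qquad \mathsf cw=Aw-\mathsf aw .
$$
Cauchy–Schwarz and Gaussian integration by parts give
$$
\|\mathsf aw\|\le\sqrt2\,\|\nabla w\|,\qquad \mathbb E\langle\mathsf cw,w'\rangle=\mathbb E\langle w,\mathsf aw'\rangle. \tag{4.2}
$$

**Definition 4.1.** A function is *tame* if it is bounded and Lipschitz in $A$, with constants independent of $n$. A function $w$ is *regular of degree $k$* if it lies in the $k$-th chaos and, for every $\eta>0$, some tame $f$ satisfies $\limsup_n\|w-f\|_2\le\eta$.

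The next two lemmas are proved in Section 4.4.

**Lemma 4.2.**

*(a) If $f$ is tame, then $J_kf$ is regular.*

*(b) If $w$ is regular of degree $k$ and $\eta>0$, there is a smooth $\widetilde w$ such that $\widetilde w$ and $\nabla\widetilde w$ are tame and*
$$
\|w-\widetilde w\|_2+\|\nabla w-\nabla\widetilde w\|_2\le\eta+o(1).
$$
*Consequently $\mathbb E\|\nabla w\|_{\rm op}^2\to0$. If $k\ge1$, then $\Gamma_w$ and $\mathsf aw$ are regular of degree $k-1$.*

*(c) If $w$ and $w'$ are regular, then $\langle w,w'\rangle-\mathbb E\langle w,w'\rangle\to0$ in $L^1$.*

Different chaoses are orthogonal in expectation. The following lemma shows that a regular function is nearly orthogonal to every polynomial of lower degree for a typical realization of $A$.

**Lemma 4.3.** *Let $w$ be $\mathbb R^n$-valued and regular of degree $k$. Let $\Gamma$ be any matrix-valued polynomial with $n$ rows, degree less than $k$, and $\|\Gamma\|_2=O(1)$. Then $\|\Gamma^\top w\|_2\to0$.*

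### 4.2 Flags

A *flag* is a matrix $W=[w_1|\cdots|w_T]$ of $\mathbb R^n$-valued regular functions, with $T$ fixed and degrees $k_1\le\dots\le k_T\le D$, such that
$$
\mathbb E\langle w_s,w_t\rangle\to\mathbb 1\{s=t\},\qquad \Big\|\mathsf aw_t-\sum_s\beta_{ts}w_s\Big\|_2\to0 . \tag{4.3}
$$
Here the $\beta_{ts}$ are constants that vanish unless $k_s=k_t-1$. By Lemma 4.2(c), $W^\top W\to I$ in probability.

**Proposition 4.4.** *Let $W$ be a flag and let $\eta_0>0$. For all large $n$ there is a state evolution of length $T$ and depth at most $D+1$, with constant independent of $n$, and a coupling such that*
$$
\mathbb E\|W-W^{\rm SE}\|+\mathbb E\|AW-Y^{\rm SE}\|\le\eta_0+o(1).
$$

We first deduce the theorem. Any finite list of regular functions of one degree can be *orthonormalized*, as follows. Pass to a subsequence along which their Gram matrix in $L^2$ converges, and form linear combinations using the eigenvectors of the limit that have positive eigenvalue. After scaling, this gives an asymptotically orthonormal list that is no longer than the original. Each original function is a constant linear combination of the new ones, up to $o(1)$ in $L^2$.

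For $0\le k\le D$, let the list $\mathcal L_k$ initially consist of the columns of $J_kF$. These are regular by Lemma 4.2(a). For $k=D,D-1,\dots,0$, orthonormalize $\mathcal L_k$ to obtain a block $W_k$, and, if $k\ge1$, append the columns of $\mathsf aW_k$ to $\mathcal L_{k-1}$. Then $W=[W_0|\cdots|W_D]$ is a flag. The block $W_k$ has at most $r(D-k+1)$ columns, so $T\le r(D+1)^2$.

By construction, $J_{\le D}F=W\Theta+o(1)$ in $L^2$ for a constant matrix $\Theta$, and $\|\Theta\|=\lim\|J_{\le D}F\|_2\le1$. By (4.1),
$$
\|F-W\Theta\|_2\le\varepsilon/10+o(1). \tag{4.4}
$$
Hence $\mathbb E\|F-W\Theta\|+\mathbb E\|AF-AW\Theta\|\le3\varepsilon/10+o(1)$. Proposition 4.4 with $\eta_0=\varepsilon/2$ completes the proof of Theorem 3.1. ∎

### 4.3 Proof of Proposition 4.4

Fix a small $\eta>0$, and choose $\widetilde w_t$ for each $w_t$ as in Lemma 4.2(b). Then $\widetilde w_t$ and $\mathsf a\widetilde w_t$ are tame. Below, $K$ denotes constants that depend on the flag but not on $\eta$ or $n$. We write $x\approx y$ when $\mathbb E\|x-y\|\le K\eta+o(1)$. Let $I_k=\{t:k_t=k\}$.

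**Step 1: A measure-preserving flow.** Fix $k$. On pairs $(A,(g_t)_{t\in I_k})$, consider the differential equation
$$
\dot A=\sum_{t\in I_k}\big(g_t\widetilde w_t^\top+\widetilde w_tg_t^\top\big),\qquad \dot g_t=-\mathsf c\widetilde w_t , \tag{4.5}
$$
where $\widetilde w_t$ and $\mathsf c\widetilde w_t$ are evaluated at the current $A$. The vector field is smooth and grows at most linearly, so the flow exists for all time.

Let $A\sim{\rm GOE}(n)$ and $g_t\sim\mathsf N(0,I_n/n)$ be independent. Their log-density is $-\frac12\|B\|^2-\frac n2\sum_t\|g_t\|^2$, up to a constant. Since $\dot B=\sqrt{n/2}\,\dot A$,
$$
{\rm div}_B\,\dot B=n\sum_t\langle g_t,\mathsf a\widetilde w_t\rangle,\qquad \langle B,\dot B\rangle=n\sum_t\langle g_t,A\widetilde w_t\rangle,\qquad {\rm div}_g\,\dot g=0 .
$$
Therefore
$$
{\rm div}_B\,\dot B+{\rm div}_g\,\dot g-\langle B,\dot B\rangle-n\sum_t\langle g_t,\dot g_t\rangle=0 .
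$$
By Liouville's theorem, the flow preserves this law exactly. We start the flow from it. At every fixed time, $A$ is then a GOE matrix independent of the $g_t$.

**Step 2: Polynomials of degree at most $k$ are nearly conserved.** Let $h$ be such a polynomial, with $\|h\|_2=O(1)$. Along the flow,
$$
\dot h=\sqrt{2n}\sum_{t\in I_k}\sum_{i,j}\widetilde w_{t,i}\,g_{t,j}\,\partial_{ij}h ,
\qquad\text{so}\qquad
\mathbb E\big[\|\dot h\|^2\mid A\big]=2\sum_{t\in I_k}\|\Gamma_h^\top\widetilde w_t\|^2 .
$$
The polynomial $\Gamma_h$ has degree less than $k$, so $\|\Gamma_h^\top w_t\|_2\to0$ by Lemma 4.3. Also $\|\Gamma_h^\top(\widetilde w_t-w_t)\|\le\|\Gamma_h\|\,\|\widetilde w_t-w_t\|$. Hölder's inequality, (G1) and (G2) now give
$$
\mathbb E\big[(1+\|A\|_{\rm op})\|\dot h\|\big]\le K\eta\,\|h\|_2+o(1). \tag{4.6}
$$
By stationarity, this bound is uniform in time. So the values of $h$ at times $0$ and $\pi/2$ agree up to $\approx$.

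**Step 3: The flow moves $g_t$ into $\mathsf cw_t$.** Let $t\in I_k$ and $x_t=\mathsf cw_t=Aw_t-\mathsf aw_t$. Applying (4.6) to $w_t$ and to $\mathsf aw_t$ gives
$$
\dot x_t\approx\dot Aw_t=\sum_{s\in I_k}\big(\langle\widetilde w_s,w_t\rangle\, g_s+\langle g_s,w_t\rangle\,\widetilde w_s\big)\approx g_t .
$$
The last step uses $\langle\widetilde w_s,w_t\rangle\approx\mathbb 1\{s=t\}$ and the independence of $g_s$ and $A$. In particular, given $A$, the variable $\langle g_s,w_t\rangle$ is centered with variance $\|w_t\|^2/n$.

By (4.2), we also have $\dot g_t=-\mathsf c\widetilde w_t\approx-x_t$. Thus the pair $(x_t,g_t)$ rotates at unit speed, up to a small forcing term. Variation of constants gives
$$
x_t(\pi/2)\approx g_t(0). \tag{4.7}
$$

**Step 4: Composing the flows.** Draw $Z,g_1,\dots,g_T$ as in Definition 2.2, and set $A^{(0)}=Z$. Let $A^{(k+1)}$ be the matrix at time $\pi/2$ under the flow for degree $k$, started from $(A^{(k)},(g_t)_{t\in I_k})$. By induction, $A^{(k)}$ is a GOE matrix that depends only on $Z$ and on the $g_s$ with $k_s<k$. We define the coupling by $A=A^{(D+1)}$.

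Let $t\in I_k$. By Step 2, $w_t$ is nearly conserved by the flows for degrees $k,\dots,D$. The polynomial $\mathsf cw_t$ has degree at most $k+1$, so it is nearly conserved by the flows for degrees $k+1,\dots,D$. Together with (4.7), this gives $w_t(A)\approx w_t(A^{(k)})$ and $\mathsf cw_t(A)\approx g_t$.

All these vectors have bounded fourth moments. Using $\|\cdot\|_2\le\|\cdot\|_1^{1/3}\|\cdot\|_4^{2/3}$, we obtain
$$
\|w_t(A)-\widetilde w_t(A^{(k)})\|_2+\|\mathsf cw_t(A)-g_t\|_2\le K\eta^{1/3}+o(1). \tag{4.8}
$$

**Step 5: The denoisers.** For $t\in I_k$, let $f_t^0$ be $\widetilde w_t(A^{(k)})$, regarded as a function of $Z$ and the earlier $g_s$. Before running the flows, we project $Z$ onto $\{\|Z\|_{\rm op}\le3\}$ and each $g_s$ onto the ball of radius $2$. These projections are $1$-Lipschitz and change the inputs with probability $o(1)$. Since $\widetilde w_t$ is bounded, they change $f^0_t$ by $o(1)$ in $L^2$.

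For such inputs, Grönwall's inequality bounds $\|A\|_{\rm op}$ and $\|g_s\|$ along all the flows by a constant independent of $n$. On a set with these bounds, the field (4.5) is Lipschitz with a constant independent of $n$, because $\widetilde w_t$ and $\mathsf a\widetilde w_t$ are tame. A second use of Grönwall's inequality shows that $f_t^0$ is Lipschitz uniformly in $n$. It is also bounded.

The Gram matrix of the $f_t^0$ in $L^2$ is within $K\eta^{1/3}+o(1)$ of the identity. Let $f_1,\dots,f_T$ be their Gram–Schmidt orthonormalization. These maps form a state evolution with batches $I_0,\dots,I_D$, and
$$
\|w_t^{\rm SE}-w_t(A)\|_2\le K\eta^{1/3}+o(1).
$$
By (4.8), (4.2) and (4.3), up to errors of the same size,
$$
b_{ts}=\mathbb E\langle g_s,w_t^{\rm SE}\rangle\simeq\mathbb E\langle\mathsf cw_s,w_t\rangle=\mathbb E\langle w_s,\mathsf aw_t\rangle\simeq\beta_{ts}.
$$
Hence $Aw_t=\mathsf cw_t+\mathsf aw_t$ is within $K\eta^{1/3}+o(1)$ of $g_t+\sum_{s<t}b_{ts}w_s^{\rm SE}$ in $L^2$. Taking $\eta$ small proves the proposition. ∎

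### 4.4 Proofs of helper lemmas

**Proof of Lemma 4.2.** (a) By the Weierstrass theorem on the compact set $\{0\}\cup\{e^{-j}:j\ge0\}$, some polynomial $p$ satisfies $|p(e^{-j})-\mathbb 1\{j=k\}|\le\eta$ for all $j$. By (G3), $p(e^{-\mathcal N})f$ is tame. It lies within $\eta\|f\|_2$ of $J_kf$ in $L^2$.

(b) Take a tame $f$ close to $w$, and let $\widetilde w=e^ke^{-\mathcal N}f$. Applying (G3) to $f$ and to the differences $f(\cdot+H)-f$ shows that $\widetilde w$ and $\nabla\widetilde w$ are tame. Since $w-\widetilde w=e^ke^{-\mathcal N}(w-f)$, fact (G1) bounds both errors by $e^k\|w-f\|_2$. Next,
$$
\|\nabla w\|_{\rm op}\le\|\nabla\widetilde w\|_{\rm op}+\|\nabla w-\nabla\widetilde w\|,
$$
and the first term is $O(n^{-1/2})$. Since $\eta$ is arbitrary, $\mathbb E\|\nabla w\|^2_{\rm op}\to0$. Finally, $\Gamma_w$ and $\mathsf aw$ are images of $\nabla w$ under linear maps of norm at most $\sqrt2$.

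(c) The inner product of two tame functions is Lipschitz, so it has variance $O(1/n)$. Now approximate $w$ and $w'$ in $L^2$. ∎

**Proof of Lemma 4.3.** Let $\delta^2=\mathbb E\|\nabla w\|_{\rm op}^2$, so that $\delta\to0$. Let $y$ be $\mathbb R^n$-valued and in chaos $i<k$, and let $\phi$ be a scalar in chaos $j\le2k$. The Leibniz rule gives
$$
\mathcal N(\phi w)=(j+k)\,\phi w-2\,\nabla w[\nabla\phi].
$$
Pairing with $y$ and using that $\mathcal N$ is self-adjoint,
$$
(j+k-i)\,\mathbb E\big[\phi\langle y,w\rangle\big]=2\,\mathbb E\big\langle y,\nabla w[\nabla\phi]\big\rangle .
$$
Since $j+k-i\ge1$, Hölder's inequality, (G1) and (G2) yield
$$
\big|\mathbb E[\phi\langle y,w\rangle]\big|\le2\delta\,\|y\|_4\|\nabla\phi\|_4\le C_k\,\delta\,\|y\|_2\|\phi\|_2 .
$$
Summing over chaos components extends this bound, with a larger $C_k$, to all $y$ of degree less than $k$ and all $\phi$ of degree at most $2k$. Taking $\phi=\langle y,w\rangle$ gives $\|\langle y,w\rangle\|_2\le C_k\delta\|y\|_2$. Square this and sum over the columns $y$ of $\Gamma$. ∎

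## 5 Proof of Theorem 3.2: Coupling in operator norm

After an AMP algorithm has run, the matrix is still an independent GOE matrix on the orthogonal complement of the iterates. We will enlarge the flag until the same is nearly true for $F$.

Let $\widetilde A\sim{\rm GOE}(n)$ be independent of everything else. For a projection $P$, define the resampled matrix
$$
\mathsf R(A,P)=A+P^\perp(\widetilde A-A)P^\perp .
$$
Let $\mathsf d$ be the $1$-Wasserstein distance between laws on $\mathbb R^{n\times n}\times\mathbb R^{n\times r}$, for the norm $\|A\|_{\rm op}+\|V\|$.

**Proposition 5.1.** *Let $\sigma\in(0,1/2)$. Along a subsequence, there are a flag $W$ and a constant matrix $\Theta$, with $\|\Theta\|\le1$, such that (4.4) holds and*
$$
\mathsf d\big((A,W\Theta),\ (\mathsf R(A,P),W\Theta)\big)\le11\sigma+o(1),
$$
*where $P$ is the projection onto the column span of $W$.*

The proposition rests on the next lemma. Applied to $\Gamma_w$, it shows that the directions in which $w$ is sensitive to $A$ are nearly spanned by regular functions of lower degree.

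**Lemma 5.2.** *Let $\Gamma$ be regular of degree $k-1$, with values in matrices with $n$ rows, and let $\tau>0$. Along a subsequence, there are an integer $m$ and an $\mathbb R^{n\times m}$-valued function $U$, which is a sum of regular functions of degrees less than $k$, with the following property. For every random orthogonal projection $P$, jointly distributed with $A$ in any way,*
$$
\mathbb E\|P^\perp\Gamma\|_{\rm op}\le\tau+\|\Gamma\|_2\,\|P^\perp U\|_2+o(1).
$$

### 5.1 Proof of the theorem

Apply Proposition 5.1 with $\sigma=\varepsilon/20$. Together with (4.4), it gives
$$
\mathsf d\big((A,F(A)),\ (\mathsf R(A,P),W\Theta)\big)\le0.65\,\varepsilon+o(1). \tag{5.1}
$$
Apply Proposition 4.4 to $W$, and consider the AMP algorithm associated with the resulting state evolution. Gluing this coupling to the one in Lemma A.1, we obtain
$$
\mathbb E\|W-W'\|+\mathbb E\|AW-A'W'\|\le\eta_0+o(1).
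$$
Define
$$
\mathsf M(W,Y)=YW^\top+WY^\top-WW^\top YW^\top+(I-WW^\top)\widetilde A(I-WW^\top).
$$
If $W^\top W=I$, then $\mathsf M(W,AW)=\mathsf R(A,P)$. Since $W^\top W\to I$ in probability and all moments are bounded,
$$
\mathbb E\|\mathsf M(W,AW)-\mathsf R(A,P)\|_{\rm op}\to0 .
$$
The same holds for $(W',A',P')$, with $P'$ as in Lemma A.1.

With probability tending to one, $\|W\|_{\rm op},\|W'\|_{\rm op}\le2$ and $\|A\|_{\rm op},\|A'\|_{\rm op},\|\widetilde A\|_{\rm op}\le3$. Under these bounds, $\mathsf M$ is Lipschitz in operator norm with an absolute constant. The complementary event contributes $o(1)$, again by the moment bounds. Thus, for an absolute constant $K_0$,
$$
\mathsf d\big((\mathsf R(A,P),W\Theta),\ (\mathsf R(A',P'),W'\Theta)\big)\le K_0\eta_0+o(1). \tag{5.2}
$$
By Lemma A.1, the second pair has the law of $(A',W'\Theta)$. Take $\eta_0=\varepsilon/(4K_0)$ and add (5.1) and (5.2). For large $n$, we obtain
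$$
\mathsf d\big((A,F(A)),\ (A',W'\Theta)\big)<\varepsilon .
$$
Finally, take a coupling that achieves this bound, and draw $Z$ from its conditional law given $(A',W'\Theta)$. ∎

### 5.2 Proof of Proposition 5.1

**Step 1: Building the flag.** We repeat the construction of Section 4.2, with additional entries in the lists. We also choose noise levels $\sigma=\sigma_D\ge\sigma_{D-1}\ge\dots\ge\sigma_0>0$.

At stage $k$, the list $\mathcal L_k$ is complete and $\sigma_k$ has been chosen. Orthonormalize $\mathcal L_k$ to obtain $W_k$, with $m_k$ columns. If $k\ge1$, let $\Gamma_k=\Gamma_{W_k}$. Then $\|\Gamma_k\|_2\to\gamma_k:=\sqrt{km_k}$, by (G1). We do the following, in order.

1. Choose $\tau_k>0$ so small that $4\sqrt{\tau_k\gamma_k}\le\sigma\sigma_k/D$.
2. Apply Lemma 5.2 to $\Gamma_k$ and $\tau_k$, obtaining $U_k$. Append the chaos components of its columns to the lists of lower degree. Also append the columns of $\mathsf aW_k$ to $\mathcal L_{k-1}$.
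3. Choose $\sigma_{k-1}\le\sigma_k$ so small that $\gamma_k\,\sigma_{k-1}\limsup\|U_k\|_2\le\tau_k$.

Only lists of lower degree grow, so the procedure ends with a flag $W=[W_0|\cdots|W_D]$. As before, (4.4) holds with $\|\Theta\|\le1$.

**Step 2: Adding noise.** Let $\Xi_k\in\mathbb R^{n\times m_k}$ be independent standard Gaussian matrices, and set
$$
\overline W_k=W_k+\sigma_k\Xi_k/\sqrt n .
$$
Let $\overline P$ be the projection onto the span of all columns of $\overline W=[\overline W_0|\cdots|\overline W_D]$. Let $\overline P_{<k}$ be the projection onto the span of the columns of $\overline W_0,\dots,\overline W_{k-1}$. It does not depend on $\Xi_k$.

By construction, $U_k=\sum_{j<k}W_jC_{jk}+o(1)$ in $L^2$, for constant matrices $C_{jk}$ with $\sum_j\|C_{jk}\|^2=\lim\|U_k\|_2^2$. For $j<k$ we have $\overline P_{<k}^\perp W_j=-\sigma_j\overline P_{<k}^\perp\Xi_j/\sqrt n$. Hence
$$
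\|\overline P_{<k}^\perp U_k\|_2\le\sigma_{k-1}\lim\|U_k\|_2+o(1).
$$
Lemma 5.2 and the choice of $\sigma_{k-1}$ now give
$$
\mathbb E\|\overline P_{<k}^\perp\Gamma_k\|_{\rm op}\le2\tau_k+o(1). \tag{5.3}
$$

**Step 3: The conditional law of the remaining block.** Given $\overline W$, the law of $B$ has density proportional to $e^{-H}$ with respect to standard Gaussian measure, where
$$
H(B)=\sum_k\frac n{2\sigma_k^2}\,\|\overline W_k-W_k(B)\|^2
$$
is a nonnegative polynomial. Condition also on $B-\overline P^\perp B\overline P^\perp$. The block $\overline P^\perp B\overline P^\perp$ then has the restriction of this density, with respect to standard Gaussian measure on $\{M\in\mathbb S_n:M=\overline P^\perp M\overline P^\perp\}$.

Since $W_0$ is constant, the gradient of the restriction of $-H$, at the realized value of $B$, equals
$$
\sum_{k\ge1}\frac{\sqrt n}{\sigma_k}\,\overline P^\perp S_k\overline P^\perp,\qquad\text{where}\quad (S_k)_{ij}=\langle\partial_{ij}W_k,\Xi_k\rangle .
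$$
Apply Lemma A.2 conditionally, with the operator norm, and recall that $A=\sqrt{2/n}\,B$. By Kantorovich duality,
$$
\mathsf d\big((A,\overline W\Theta),\ (\mathsf R(A,\overline P),\overline W\Theta)\big)\le\sum_{k\ge1}\frac{\sqrt2}{\sigma_k}\,\mathbb E\big\|\overline P_{<k}^\perp S_k\overline P_{<k}^\perp\big\|_{\rm op}. \tag{5.4}
$$
Here we used that the range of $\overline P$ contains that of $\overline P_{<k}$.

Fix $k$ and condition on everything except $\Xi_k$. Then $S=\overline P_{<k}^\perp S_k\overline P_{<k}^\perp$ has the form $\sum_l\xi_lM_l$, with independent standard Gaussians $\xi_l$ and symmetric matrices $M_l$. Moreover,
$$
\sum_lM_l^2\preceq\overline P_{<k}^\perp\Gamma_k\Gamma_k^\top\overline P_{<k}^\perp .
$$
Wick's formula and the inequality ${\rm tr}(M_lM_{l'}M_lM_{l'})\le{\rm tr}(M_l^2M_{l'}^2)$ give
$$
\mathbb E_{\Xi_k}{\rm tr}\,S^4\le3\,{\rm tr}\Big[\Big(\sum_lM_l^2\Big)^2\Big]\le3\,\|\overline P_{<k}^\perp\Gamma_k\|_{\rm op}^2\,\|\Gamma_k\|^2 .
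$$
By Jensen's inequality, Cauchy–Schwarz and (5.3),
$$
\mathbb E\|S\|_{\rm op}\le2\sqrt{2\tau_k\gamma_k}+o(1).
$$
By the choice of $\tau_k$, the right side of (5.4) is at most $\sigma+o(1)$.

**Step 4: Removing the noise.** We have $\mathbb E\|\overline W\Theta-W\Theta\|\le\sigma$ and $\|\overline W-W\|_{\rm op}\le\sigma+o_{\mathbb P}(1)$. Since $W^\top W\to I$, the projections $P$ and $\overline P$ have equal rank with probability tending to one. Then
$$
\|P-\overline P\|_{\rm op}=\|\overline P^\perp P\|_{\rm op}\le\sigma+o_{\mathbb P}(1).
$$
It follows that
$$
\mathbb E\|\mathsf R(A,\overline P)-\mathsf R(A,P)\|_{\rm op}\le2\,\mathbb E\big[\|P-\overline P\|_{\rm op}\|\widetilde A-A\|_{\rm op}\big]\le8\sigma+o(1).
$$
The two replacements of $\overline W\Theta$ by $W\Theta$ cost $\sigma$ each, and (5.4) costs $\sigma$. The total is $11\sigma+o(1)$. ∎

### 5.3 Proof of Lemma 5.2

The leading singular subspace of $\Gamma$ is stable under perturbations, but its singular vectors need not be. We obtain a Lipschitz basis by transporting one along a path.

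**Step 1: The leading subspace.** Each singular value $s_i(\Gamma)$ is a $1$-Lipschitz function of $\Gamma$. By tame approximation, $s_i(\Gamma)-\mathbb Es_i(\Gamma)\to0$ in $L^2$. Pass to a subsequence along which $\mathbb Es_i(\Gamma)\to\lambda_i$ for every $i$. Then $\sum_i\lambda_i^2<\infty$. Let $m$ be the number of $\lambda_i$ exceeding $\tau/2$. If $m=0$, there is nothing to prove.

Otherwise, choose $\lambda_{m+1}<a<a'<\lambda_m$. Let $\chi:\mathbb R\to[0,1]$ be even and Lipschitz, equal to $0$ on $[0,a]$ and to $1$ on $[a',\infty)$. Define
$$
Q(A)=\chi\big((\Gamma\Gamma^\top)^{1/2}\big).
$$
Applying (2.1) to the symmetric dilation of $\Gamma$ shows that $Q$ is a $\kappa$-Lipschitz function of $\Gamma$, with $\kappa$ independent of $n$. With probability tending to one, $Q$ is the projection onto the top $m$ left singular vectors. Thus
$$
\mathbb E\|(I-Q)\Gamma\|_{\rm op}\le\tau/2+o(1),\qquad \|Qx\|\le\|\Gamma^\top x\|/a\quad\text{for all }x. \tag{5.5}
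$$

**Step 2: A Lipschitz basis.** Fix $\rho>0$ with $3\rho\limsup\|\Gamma\|_2\le\tau/2$. Let $A_0$ be an independent GOE matrix. For an integer $N$ and $0\le j\le N$, put
$$
A_j=\cos\!\Big(\frac{\pi j}{2N}\Big)A_0+\sin\!\Big(\frac{\pi j}{2N}\Big)A,\qquad Q_j=Q(A_j).
$$
Consecutive matrices are GOE with correlation $\cos(\pi/(2N))$. Since $\Gamma$ lies in chaos $k-1$,
$$
\mathbb E\|Q_j-Q_{j-1}\|^2\le2\kappa^2\big(1-\cos^{k-1}(\pi/(2N))\big)\|\Gamma\|_2^2=O(N^{-2}).
$$
Let $V_0$ consist of the top $m$ left singular vectors of $\Gamma(A_0)$. Set $V_j=Q_jV_{j-1}$ and $V=V_N$. Always $\|V_j\|_{\rm op}\le1$.

On the event that all $Q_j$ are rank-$m$ projections as in Step 1,
$$
\|V_{j-1}\|^2-\|V_j\|^2=\|(Q_{j-1}-Q_j)V_{j-1}\|^2\le\|Q_j-Q_{j-1}\|^2 .
$$
On this event, $Q(A)-VV^\top$ is positive semidefinite with trace $m-\|V\|^2$. Its operator norm never exceeds one. Therefore
$$
\mathbb E\|Q(A)-VV^\top\|_{\rm op}^2\le O(1/N)+o(1).
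$$
Fix $N$ so that the first term is at most $\rho^2/2$.

Now form $\widetilde V$ from the same $V_0$, using a tame approximation $\widetilde\Gamma$ in place of $\Gamma$ in $Q_1,\dots,Q_N$. For each fixed $A_0$, the function $\widetilde V$ is tame in $A$, with constants independent of $A_0$. Telescoping gives
$$
\|V-\widetilde V\|_2\le N\kappa\,\|\Gamma-\widetilde\Gamma\|_2 .
$$
Choose $\widetilde\Gamma$ accurate enough, and then fix a value of $A_0$ at least as good as the average. With expectations now over $A$ alone, we obtain
$$
\mathbb E\|Q-VV^\top\|_{\rm op}^2+\|V-\widetilde V\|_2^2\le\rho^2+o(1). \tag{5.6}
$$

**Step 3: The basis has low degree.** Fix $\ell\ge k$ and let $R=\sum_{j=k}^{\ell}J_j\widetilde V$. By Lemmas 4.2(a) and 4.3, $\|\Gamma^\top R\|_2\to0$. Then $\|QR\|_2\to0$, by (5.5). Since $V=QV_{N-1}$, it follows that $\mathbb E\langle R,V\rangle\to0$. By (5.6),
$$
\|R\|_2^2=\mathbb E\langle R,\widetilde V\rangle\le(\rho+o(1))\|R\|_2+o(1).
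$$
Hence $\limsup\|R\|_2\le\rho$. By (4.1), the components of $\widetilde V$ above degree $\ell$ are negligible as $\ell\to\infty$, uniformly in $n$. So $U=J_{\le k-1}\widetilde V$ satisfies $\|V-U\|_2\le2\rho+o(1)$. It is a sum of regular functions of degrees less than $k$.

Finally, write
$$
\Gamma=(I-Q)\Gamma+(Q-VV^\top)\Gamma+(V-U)V^\top\Gamma+UV^\top\Gamma .
$$
The expected operator norms of the first three terms sum to at most $\tau/2+3\rho\|\Gamma\|_2+o(1)\le\tau+o(1)$. After multiplication by $P^\perp$, the last term contributes at most $\|P^\perp U\|_2\|\Gamma\|_2$. ∎

## 6 Discussion

For Gaussian matrices, the Lipschitz property alone yields a state evolution, and Lipschitz algorithms coincide with AMP up to small errors in operator norm and in the output. The results have several limits.

First, the state evolution is approximate, and $C$ and $n_0$ are not explicit. For a given saddle iteration, our theorems do not replace the exact equations and finite-sample bounds of [1]. Second, the depth is polynomial in $L/\varepsilon$ in both theorems, but we prove a polynomial bound on the length only in Theorem 3.1.

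Third, the denoisers are built from $F$, and we make no claim about their computational cost. If $F$ depends on a planted signal, so may the denoisers. The theorems then describe the estimator but do not give a lower bound for estimation.

Finally, Corollary 3.3 equates two thresholds without evaluating them, whereas [7, 9, 10] give formulas in specific models. We also do not treat the Gaussian tensors that appear in [7, 10]. It would be natural to look for a tensor version of the flow (4.5).

## References

[1] M. Celentano, C. Cheng, A. Pananjady and K. A. Verchand. State evolution beyond first-order methods I: Rigorous predictions and finite-sample guarantees. arXiv:2507.19611, 2025.

[2] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Comm. Math. Phys.* 325, 2014.

[3] M. Bayati and A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory* 57, 2011.

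[4] R. Berthier, A. Montanari and P.-M. Nguyen. State evolution for approximate message passing with non-separable functions. *Inf. Inference* 9, 2020.

[5] M. Celentano, A. Montanari and Y. Wu. The estimation error of general first order methods. *COLT*, 2020.

[6] G. Reeves. Dimension-free bounds for generalized first-order methods via Gaussian coupling. arXiv:2508.10782, 2025.

[7] B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. *Comm. Pure Appl. Math.* 78, 2025.

[8] A. El Alaoui, A. Montanari and M. Sellke. Optimization of mean-field spin glasses. *Ann. Probab.* 49, 2021.

[9] B. Huang, M. Sellke and N. Sun. Algorithmic threshold for high-dimensional projection pursuit I: general theory. arXiv:2608.29416, 2026.

[10] A. Montanari and E. Subag. Tight Lipschitz hardness for solving random polynomial equations. arXiv:2611.28390, 2026.

[11] A. Montanari and A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. *Probab. Theory Related Fields*, 2025.

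[12] D. Fu, C. Jones, Y. Sohn and A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830, 2026.

[13] C. Jones and L. Pesenti. Fourier analysis of iterative algorithms. *ICALP*, 2025.

[14] P. C. Bellec and C.-H. Zhang. Debiasing convex regularized estimators and interval estimation in linear models. *Ann. Statist.* 51, 2023.

[15] D. Nualart and G. Peccati. Central limit theorems for sequences of multiple stochastic integrals. *Ann. Probab.* 33, 2005.

[16] A. B. Cruzeiro. Équations différentielles sur l'espace de Wiener et formules de Cameron–Martin non-linéaires. *J. Funct. Anal.* 54, 1983.

[17] T. Kato. On the adiabatic theorem of quantum mechanics. *J. Phys. Soc. Japan* 5, 1950.

[18] F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. *J. Funct. Anal.* 173, 2000.

[19] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

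## Appendix A: Ancillary results

The first lemma is the usual state evolution for AMP [2, 4, 6]. We include a proof in the form that we use.

**Lemma A.1.** *Consider a sequence of state evolutions with fixed length $T$ and fixed constant. The associated AMP algorithms can be coupled with them so that*
$$
\mathbb E\|W'-W^{\rm SE}\|+\mathbb E\|A'W'-Y^{\rm SE}\|\to0,\qquad W'^\top W'\to I\ \text{ in probability}.
$$
*Moreover, there is a rank-$T$ projection $P'$, whose range contains the columns of $W'$, such that $(\mathsf R(A',P'),W')$ has the same law as $(A',W')$.*

*Proof.* Let $q_1,\dots,q_T$ be the Gram–Schmidt vectors of $w'_1,\dots,w'_T$, choosing any new orthogonal unit vector when a step degenerates. Let $P_t$ be the projection onto the span of $q_1,\dots,q_t$. Each $q_t$ is determined by $Z$ and $A'q_1,\dots,A'q_{t-1}$.

By induction and rotational invariance, the conditional law of $P_{t-1}^\perp A'P_{t-1}^\perp$ given these variables is that of $P_{t-1}^\perp\widetilde AP_{t-1}^\perp$. The same statement after step $T$ proves the last claim, with $P'=P_T$.

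Let $\widetilde g_t\sim\mathsf N(0,I_n/n)$ be independent of each other and of $(A',Z)$, and set $g_t=P_t^\perp A'q_t+P_t\widetilde g_t$. The $g_t$ are then independent $\mathsf N(0,I_n/n)$ vectors, independent of $Z$. We have $\langle q_t,A'q_t\rangle=O_{\mathbb P}(n^{-1/2})$, and $\langle q_s,A'q_t\rangle=\langle g_s,q_t\rangle$ for $s<t$. Hence
$$
A'q_t=g_t+\sum_{s<t}\langle g_s,q_t\rangle\,q_s+O_{\mathbb P}(n^{-1/2}). \tag{A.1}
$$
Build the state evolution from these $g_t$ and $Z$. By the Gaussian Poincaré inequality, $\langle w_s^{\rm SE},w_t^{\rm SE}\rangle-\mathbb 1\{s=t\}$ and $\langle g_s,w_t^{\rm SE}\rangle-b_{ts}$ tend to zero in probability.

Suppose that $\|z_s-g_s\|\to0$ in probability for all $s<t$. Then $\|w'_s-w_s^{\rm SE}\|\to0$ for $s\le t$, since the denoisers are Lipschitz. These vectors are asymptotically orthonormal, so $\|q_s-w'_s\|\to0$ as well. Now (A.1) gives $\|z_t-g_t\|\to0$, which completes the induction. Bounded second moments upgrade the convergence to $L^1$. ∎

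**Lemma A.2.** *Let $\gamma$ be standard Gaussian measure on a Euclidean space, and let $|\cdot|$ be any norm on that space. Let $\mu$ be the probability measure proportional to $e^{-H}\gamma$, where $H$ is a nonnegative polynomial. If $\phi$ is $1$-Lipschitz for $|\cdot|$, then*
$$
\Big|\int\phi\,d\mu-\int\phi\,d\gamma\Big|\le\int|\nabla H|\,d\mu .
$$

*Proof.* Let $\phi_s=e^{-s\mathcal N}\phi$, where $\mathcal N$ is the Ornstein–Uhlenbeck operator of $\gamma$. For $s>0$, this function is smooth and $e^{-s}$-Lipschitz for $|\cdot|$. It tends to $\int\phi\,d\gamma$ as $s\to\infty$. Integration by parts gives
$$
\Big|\frac d{ds}\int\phi_s\,d\mu\Big|=\Big|\int\langle\nabla\phi_s,\nabla H\rangle\,d\mu\Big|\le e^{-s}\int|\nabla H|\,d\mu .
$$
Integrate over $s\in(0,\infty)$. ∎
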